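\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\epsilon}
\newcommand{\st}[2]{\xrightarrow{C_{#1}^{#2}}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title[A Sharp Arithmeticity Criterion]{A Sharp Arithmeticity Criterion for Symplectic Hypergeometric Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the symplectic hypergeometric group of a primitive pair of integral polynomials is arithmetic if the leading coefficient of their difference is at most $3$ in absolute value, and that this bound is the best possible in every degree. For any fixed value of the coefficient, almost all the groups are arithmetic. We also prove that the monodromy group of the Dwork family is thin in every even degree $n\geq 4$.
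\end{abstract}
\maketitle

\section{Introduction}

This paper is about the monodromy of the hypergeometric equation of type $_nF_{n-1}$,
\[(\theta+\beta_1-1)\cdots(\theta+\beta_n-1)u=z(\theta+\alpha_1)\cdots(\theta+\alpha_n)u,\qquad \theta=z\frac{d}{dz},\]
on $\mathbb P^1\setminus\{0,1,\infty\}$. Put $f=\prod(X-e^{2\pi i\alpha_j})$ and $g=\prod(X-e^{2\pi i\beta_j})$. When $f$ and $g$ are coprime, a theorem of Levelt (see \cite{BH}) identifies the monodromy group with the {\it hypergeometric group} $\Gamma=\Gamma(f,g)$ generated by the companion matrices $A$ and $B$ of $f$ and $g$.

Throughout, $n\geq4$ is even. We call $(f,g)$ an {\it admissible pair} if $f,g\in\Z[X]$ are monic of degree $n$, reciprocal (that is, $X^nf(1/X)=f(X)$, and likewise for $g$), coprime, and not both polynomials in $X^k$ for any $k\geq2$. The roots need not be roots of unity. For such a pair, Beukers and Heckman \cite{BH} show that $\Gamma$ preserves a non-degenerate symplectic form $\Omega$ on $\Q^n$ and is Zariski dense in $\Sp_\Omega$. The group is {\it arithmetic} if its index in $\Sp_\Omega(\Z)$ is finite, and {\it thin} otherwise. Sarnak \cite{Sar} asks which pairs are of which kind.

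Write
\begin{equation}\label{series}
\frac{f-g}{f}=a_1X+a_2X^2+a_3X^3+\cdots,\qquad c=a_1=\operatorname{tr}B-\operatorname{tr}A.
\end{equation}
Thus $c$ is the coefficient of $X^{n-1}$ in $f-g$. It is either zero or the leading coefficient of $f-g$. Singh and Venkataramana \cite[Theorem 1.1]{SV} proved that $\Gamma$ is arithmetic when the leading coefficient is $\pm1$ or $\pm2$. Their argument needs the matrices
\begin{equation}\label{two}
\begin{pmatrix}1&c\\0&1\end{pmatrix},\qquad \begin{pmatrix}1&0\\c&1\end{pmatrix}
\end{equation}
to generate a subgroup of finite index in $\SL_2(\Z)$, which is false for $|c|\geq3$. Nevertheless, the true bound is $3$.

\begin{theorem}\label{mainth}
Let $(f,g)$ be an admissible pair with $|c|\leq3$. Then $\Gamma(f,g)$ is arithmetic. In particular, this holds if the leading coefficient of $f-g$ is at most $3$ in absolute value.
\end{theorem}

No further value of $c$ can be added, in any degree.

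\begin{theorem}\label{sharp}
For every even $n\geq4$ and every integer $c$ with $|c|\geq4$, there is an admissible pair of degree $n$ such that $f-g$ has leading coefficient $c$ and $\Gamma(f,g)$ is thin.
\end{theorem}

For a given $c$, however, thin groups are exceptional. By the {\it height} of a pair we mean the largest absolute value of a coefficient of $f$ or $g$.

\begin{theorem}\label{almostall}
Fix an even $n\geq4$.
\begin{enumerate}
\item If $(f,g)$ is admissible, $a_1a_2\neq0$, and $a_3$ has a divisor $d>1$ with $d\equiv\pm1\pmod{a_1a_2}$, then $\Gamma(f,g)$ is arithmetic.
\item Fix any integer $c$. Among the admissible pairs of height at most $H$ with $a_1=c$, the proportion with arithmetic group tends to $1$ as $H\to\infty$.
\item Among all admissible pairs of height at most $H$, the proportion with thin group tends to $1$ as $H\to\infty$.
\end{enumerate}
\end{theorem}

The arithmeticity statements come from a result on groups containing four transvections. For $w\in\Q^n$, put $C_w(x)=x+\Omega(x,w)w$. A {\it chain of type} $(c,b,h)\in\Z^3$ in a group $\Gamma\subset\Sp_\Omega(\Z)$ consists of four linearly independent vectors $v_0,\dots,v_3\in\Q^n$ such that $C_{v_i}\in\Gamma$ for each $i$ and
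\begin{equation}\label{gram}
\big(\Omega(v_i,v_j)\big)=\begin{pmatrix}0&c&b&h\\-c&0&c&b\\-b&-c&0&c\\-h&-b&-c&0\end{pmatrix}.
\end{equation}

\begin{theorem}\label{criterion}
Let $\Omega$ be a non-degenerate symplectic form on $\Q^n$, and let $\Gamma\subset\Sp_\Omega(\Z)$ be a Zariski dense subgroup with a chain of type $(c,b,h)$. Then $\Gamma$ has finite index in $\Sp_\Omega(\Z)$ in each of the following cases:
\begin{enumerate}
\item $|c|\leq3$;
\item $bc\neq0$, and $h$ has a divisor $d>1$ with $d\equiv\pm1\pmod{bc}$.
\end{enumerate}
\end{theorem}

The main idea is to replace the group generated by the matrices (\ref{two}) by an affine action. The transvections along $v_1,v_2,v_3$ act on the triples $\big(\Omega(x,v_i)\big)_{1\leq i\leq3}$. If two different vectors in the orbit of $v_0$ have the same triple, then $\Gamma$ is arithmetic (Lemma \ref{collision}). For $c=3$, this observation and some congruences dispose of all but fourteen types.

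Section \ref{special} treats those fourteen types, by computations which can be checked by hand. Theorem \ref{criterion} is proved in Section \ref{criterionproof}. Theorem \ref{mainth} and the first two parts of Theorem \ref{almostall} are deduced from it in Section \ref{mainproof}. Theorem \ref{sharp} and the last part of Theorem \ref{almostall} are proved in Section \ref{thinproof}. Section \ref{dworkproof} proves Theorem \ref{dwork} below, and Section \ref{remarks} lists what remains open.

The pairs which occur in algebraic geometry are products of cyclotomic polynomials $\Phi_d$. The roots of $\Phi_d$ have sum $\pm1$ if $d$ is squarefree, and sum $0$ otherwise. Hence Theorem \ref{mainth} gives the following.

\begin{corollary}
Let $(f,g)$ be admissible, with $fg=\Phi_{d_1}\cdots\Phi_{d_r}$. If at most three of $d_1,\dots,d_r$ are squarefree, then $\Gamma(f,g)$ is arithmetic.
\end{corollary}

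The best known cyclotomic pair is that of the Dwork family of Calabi--Yau hypersurfaces. Its group is thin for $n=4$ by Brav and Thomas \cite{BT}, and for $n=6$ by Bajpai, Dona and Nitsche \cite{BDN2}. It has been conjectured to be thin for every even $n\geq4$ (see \cite[Section 3.5]{Sar} and \cite[Example 1]{BDN2}). We prove this conjecture.

\begin{theorem}\label{dwork}
Let $n\geq4$ be even, $f=(X-1)^n$ and $g=\frac{X^{n+1}-1}{X-1}$. The $n+1$ transvections $B^j(A^{-1}B)B^{-j}$, $0\leq j\leq n$, freely generate a subgroup of finite index in $\Gamma(f,g)$. In particular, $\Gamma(f,g)$ is thin.
\end{theorem}

\begin{remark}
The cyclotomic pairs of degrees $4$ and $6$ have been classified, case by case and often with a computer, in \cite{SV,BT,Si1,Si2,DFH,BDSS,BSS,BDN1,BDN2,RTTW} and the papers cited there. Theorem \ref{mainth} gives a uniform proof for those with $|c|=3$, among them $18$ of the $51$ pairs in \cite[Table 2]{SV}.

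In arbitrary degree, the closest result is due to Sahu \cite{Sah}, who adapts a construction of Venkataramana \cite{Ve2}. He proves arithmeticity for coprime pairs $\big(f_0(X)P(X^9),\,g_0(X)Q(X^9)\big)$, where $(f_0,g_0)$ is one of eight pairs of degree $4$ with $|c|\geq3$, and indicates similar families built from degree $6$. We share with these papers the use of the first few coefficients $a_k$ to control a group generated by a few transvections. We also rely on the criterion of Bajpai, Dona and Nitsche \cite{BDN1} recalled in Lemma \ref{small}. The case $c=0$ of Theorem \ref{mainth} is immediate from that criterion; the substance of the theorem is the case $|c|=3$.
\end{remark}

\begin{remark}
The ping-pong argument of Section \ref{thinproof}, with cones and a reversing involution, follows the pattern of \cite{BT,BDN2}. Part (3) of Theorem \ref{almostall} is in the spirit of the generic thinness theorem of Fuchs and Rivin \cite{FR} for subgroups of $\SL_n(\Z)$. Yu and Zhang \cite{YZ} have a Hodge theoretic criterion for thinness in weight three.
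\end{remark}

\section{Proof of Arithmeticity in Fourteen Special Cases}\label{special}

In this section and the next, $\Gamma$ is a Zariski dense subgroup of $\Sp_\Omega(\Z)$. A non-zero vector $w\in\Q^n$ is called a {\it root} if $C_w\in\Gamma$. Since $\gamma C_w\gamma^{-1}=C_{\gamma w}$, the set of roots is stable under $\Gamma$.

\subsection{Roots with small pairing}

We use the following result \cite[Lemma 1]{BDN1}, which is derived there from \cite[Theorem 1.2]{SV} and rests on \cite{Ve1}: {\it for $n\geq4$, a Zariski dense subgroup of $\Sp_\Omega(\Z)$ has finite index if it contains two transvections whose directions are linearly independent and $\Omega$-orthogonal.} The next lemma combines it with the argument of \cite{SV}.

\begin{lemma}\label{small}
If there are linearly independent roots $x,w$ with $\Omega(x,w)\in\{0,\pm1,\pm2\}$, then $\Gamma$ is arithmetic.
\end{lemma}

\begin{proof}
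If $\Omega(x,w)=0$, this is the result just quoted. Otherwise let $\Pi=\Q x+\Q w$. The group $\langle C_x,C_w\rangle$ is trivial on $\Pi^\perp$, and in the basis $x,w$ it acts on $\Pi$ as a subgroup of finite index in $\SL_2(\Z)$. It therefore contains a non-trivial power of $C_p$ for every non-zero $p\in\Pi$. By Zariski density there is a root $u\in\Gamma w$ outside $\Pi$. Choose $p\neq0$ in $\Pi\cap u^\perp$, and apply the quoted result to the directions $p$ and $u$.
\end{proof}

\subsection{The computations}

Let $v_0,\dots,v_3$ be a chain of type $(c,b,h)$, and write $C_i=C_{v_i}$. To a vector $x$ we attach the row $y=(y_0,y_1,y_2,y_3)$, where $y_i=\Omega(x,v_i)$. The row of $v_i$ is the $i$-th row $r_i$ of the matrix (\ref{gram}), counted from $0$. The transformation $C_i^m$ acts on rows by
\begin{equation}\label{move}
y\longmapsto y+my_ir_i.
\end{equation}

\begin{lemma}\label{fourteen}
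The group $\Gamma$ is arithmetic if it has a chain of type $(3,3,h)$ with $h\in\{\pm3,\pm4\}$, or of type $(3,4,h)$ with $h\in\{\pm3,\pm4,\pm5,\pm6,7,17\}$.
\end{lemma}

\begin{proof}
In each case we start from $r_0$ or $r_2$ and apply (\ref{move}) repeatedly. We arrive at the row $y$ of a root $x$ such that, for some $i$, we have $|y_i|\leq2$ and $y$ is not proportional to $r_i$. Lemma \ref{small} then applies to $x$ and $v_i$.

{\footnotesize
\medskip\noindent{\it Types $(3,3,h)$, for $h=-4,-3,3,4$ in this order.}
\begin{align*}
&(0,3,3,-4)\st1{-1}(9,3,-6,-13)\st2{-1}(-9,-15,-6,5)\st3{-1}(-29,\mathbf0,9,5);\\
&(0,3,3,-3)\st1{}(-9,3,12,6)\st3{}(9,-15,-6,6)\st2{}(27,3,-6,-12)\\
&\qquad\st13(\mathbf0,3,21,15);\\
&(0,3,3,3)\st2{}(-9,-6,3,12)\st1{}(9,-6,-15,-6)\st3{}(27,12,3,-6)\\
&\qquad\st23(\mathbf0,-15,3,21);\\
&(0,3,3,4)\st2{}(-9,-6,3,13)\st1{}(9,-6,-15,-5)\st3{}(29,9,\mathbf0,-5).
\end{align*}
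{\it Types $(3,4,h)$ with $h<0$.} We have
\[(0,3,4,h)\st1{-1}(9,3,-5,h-12)\st2{-1}(-11,-12,-5,h+3).\]
This settles $h=-3,-4,-5$. For $h=-6$, applying $C_3$ next gives $(-29,\mathbf0,4,-3)$.

\medskip\noindent{\it Types $(3,4,h)$, for $h=17,7,6$ in this order.}
\begin{align*}
&(0,3,4,17)\st2{-2}(32,27,4,-7)\st3{-1}(-87,\mathbf{-1},-17,-7);\\
&(0,3,4,7)\st2{-1}(16,15,4,-5)\st3{-1}(-19,-5,-11,-5)\st1{-1}(-34,-5,4,15)\\
&\qquad\st2{-2}(\mathbf{-2},19,4,-9);\\
&(0,3,4,6)\st2{-1}(16,15,4,-6)\st3{-1}(-20,-9,-14,-6)\st1{-1}(-47,-9,13,30)\\
&\qquad\st2{-1}(5,30,13,-9)\st0{-2}(5,\mathbf0,-27,-69).
\end{align*}
{\it Type $(3,4,5)$.}
\begin{align*}
&(-4,-3,0,3)\st0{-1}(-4,9,16,23)\st1{-1}(23,9,-11,-13)\\
&\qquad\st2{-1}(-21,-24,-11,20)\st0{-1}(-21,39,73,125)\st1{-1}(96,39,-44,-31)\\
&\qquad\st3{}(251,163,49,-31)\st2{}(55,16,49,116)\st1{-1}(103,16,\mathbf1,52).
\end{align*}
{\it Type $(3,4,4)$.}
\begin{align*}
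&(-4,-3,0,3)\st0{-1}(-4,9,16,19)\st1{-1}(23,9,-11,-17)\\
&\qquad\st2{-1}(-21,-24,-11,16)\st0{-1}(-21,39,73,100)\st1{-1}(96,39,-44,-56)\\
&\qquad\st3{}(320,263,124,-56)\st2{}(-176,-109,124,316)\\
&\qquad\st1{}(151,-109,-203,-120)\st3{}(631,371,157,-120)\\
&\qquad\st2{}(3,-100,157,351)\st0{11}(3,\mathbf{-1},289,483).
\end{align*}
{\it Type $(3,4,3)$.}
\begin{align*}
&(0,3,4,3)\st1{-1}(9,3,-5,-9)\st2{-1}(-11,-12,-5,6)\st3{-1}(7,12,13,6)\\
&\qquad\st1{}(-29,12,49,54)\st0{}(-29,-75,-67,-33)\st3{}(70,57,32,-33)\\
&\qquad\st2{}(-58,-39,32,63)\st0{-1}(-58,135,264,237)\\
&\qquad\st1{-1}(347,135,-141,-303)\st2{-1}(-217,-288,-141,120)\\
&\qquad\st3{-1}(143,192,219,120)\st1{}(-433,192,795,888)\\
&\qquad\st0{}(-433,-1107,-937,-411)\st3{}(800,537,296,-411)\\
&\qquad\st2{}(-384,-351,296,477)\st0{-1}(-384,801,1832,1629)\\
&\qquad\st1{-1}(2019,801,-571,-1575)\st2{-1}(-265,-912,-571,138)\\
&\qquad\st3{-1}(149,-360,-157,138)\st0{}(149,87,439,585)\\
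&\qquad\st1{-2}(671,87,-83,-111)\st2{-2}(7,-411,-83,387)\st03(7,-348,\mathbf1,450).
\end{align*}}%
This covers all fourteen types.
\end{proof}

The type $(3,4,3)$ occurs in the group of degree four numbered $40$ in \cite{BDN1}. The periodic part of the last computation was suggested by the word found there by computer.

\section{Proof of Theorem \ref{criterion}}\label{criterionproof}

By Lemma \ref{small} we may assume that $b$, $c$ and $h$ are non-zero.

\subsection{An affine action}

Let $G=\langle C_1,C_2,C_3\rangle$ and $W=\Z v_1+\Z v_2+\Z v_3$. The orbit $Gv_0$ consists of roots and lies in $v_0+W$. In particular, two different vectors of this orbit are linearly independent, and none of them is a multiple of $v_1$, $v_2$ or $v_3$. For $x\in Gv_0$, write $[x]=[y_1,y_2,y_3]$ for the last three entries of its row. By (\ref{move}), the transformations $C_1^m$, $C_2^m$ and $C_3^m$ add to $[x]$ the triples
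\[my_1[0,c,b],\qquad my_2[-c,0,c],\qquad my_3[-b,-c,0],\]
respectively. By Lemma \ref{small}, the group $\Gamma$ is arithmetic if some $[x]$ has an entry in $\{0,\pm1,\pm2\}$.

\begin{lemma}\label{collision}
If $x\neq x'$ are in $Gv_0$ and $[x]=[x']$, then $\Gamma$ is arithmetic.
\end{lemma}

\begin{proof}
The non-zero vector $e=x'-x$ lies in $W$ and is orthogonal to $W$. Hence $G$ fixes $e$. Choose $\gamma\in G$ with $\gamma x=x+e$. Then $\gamma^\ell x=x+\ell e$ for every $\ell$.

Put $p=\Omega(x,v_1)$, which we may assume to be non-zero, and put $m=\Omega(x,e)\in\Z$. The vectors $C_1^mx=x+mpv_1$ and $\gamma^{p^2}x=x+p^2e$ lie in $Gv_0$, and
\[\Omega(x+mpv_1,\,x+p^2e)=p^2m-mp^2=0.\]
They are different, because $e$ is not a multiple of $v_1$: indeed $\Omega(e,v_2)=0$, while $\Omega(v_1,v_2)=c\neq0$. Now apply Lemma \ref{small}.
\end{proof}

For $m\in\Z$, put $z=h+bcm$ and
\[P=C_1^mv_0=v_0+cmv_1,\qquad Q=C_2^mv_0=v_0+bmv_2.\]
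Then
\begin{equation}\label{PQ}
[P]=[c,\ b+c^2m,\ z],\qquad [Q]=[c-bcm,\ b,\ z].
\end{equation}

\begin{corollary}\label{divides}
If $m\neq0$ and $z$ divides $cm$, then $\Gamma$ is arithmetic.
\end{corollary}

\begin{proof}
Write $cm=kz$. Then $[C_3^kP]=[c-bcm,b,z]=[Q]$. The coefficient of $v_1$ is $cm\neq0$ in $C_3^kP$, and is zero in $Q$. So Lemma \ref{collision} applies.
\end{proof}

\subsection{Proof of part (2)}

Replacing $d$ by $-d$ if necessary, we have $h=dz$ with $d\equiv1\pmod{bc}$ and $d\neq1$. The integer $m=z(1-d)/(bc)$ is a non-zero multiple of $z$, and $h+bcm=z$. The assertion follows from Corollary \ref{divides}.

\subsection{Proof of part (1)}

For $|c|\leq2$, apply Lemma \ref{small} to $v_0,v_1$. Suppose that $|c|=3$.

In any chain, we may replace $v_0$ by $C_1^kv_0=v_0+kcv_1$ and $v_3$ by $C_2^{-k}v_3=v_3+kcv_2$. The new chain has type
\begin{equation}\label{twist}
(c,\ b+kc^2,\ h+2kbc+k^2c^3).
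\end{equation}
Reversing the order of the vectors gives the type $(-c,-b,-h)$, and replacing $v_i$ by $(-1)^iv_i$ gives the type $(-c,b,-h)$. We may therefore assume that $c=3$ and $0\leq b\leq4$. If $b\leq2$, Lemma \ref{small} applies to $v_0,v_2$. Two cases remain.

\medskip\noindent{\it The case $b=4$.} Choose $m$ so that $z=h+12m$ satisfies $|z|\leq6$. If $|z|=6$ there are two choices, and we take the even one. By (\ref{PQ}),
\[[P]=[3,\ 4+9m,\ z],\qquad [Q]=[3-12m,\ 4,\ z].\]
Powers of $C_3$ change $y_1$ by arbitrary multiples of $4z$, and $y_2$ by arbitrary multiples of $3z$. Thus we are done if $|z|\leq2$, or if $4+9m$ is congruent modulo $3z$ to one of $0,\pm1,\pm2$, or if $3-12m$ is congruent modulo $4z$ to one of these numbers.

If $m=0$ and $|z|\geq3$, then $h\in\{\pm3,\pm4,\pm5,\pm6\}$, and Lemma \ref{fourteen} applies. Let $m\neq0$. Corollary \ref{divides} settles the cases $z=\pm3$ and $z=\pm6$, and every case in which $z$ divides $m$. The remaining possibilities are as follows.
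\[
\begin{array}{c|c|l}
z&m\bmod|z|&\text{congruence}\\ \hline
\pm4&1&4+9m\equiv1\pmod{12}\\
\pm4&2&4+9m\equiv-2\pmod{12}\\
\pm4&3&3-12m\equiv-1\pmod{16}\\
\pm5&1&4+9m\equiv-2\pmod{15}\\
\pm5&2&3-12m\equiv-1\pmod{20}\\
\pm5&3&4+9m\equiv1\pmod{15}\\
\pm5&4&\text{see below}
\end{array}
\]
In the last line, write $m=5t-1$, so that $h=z+12-60t$. Since $[C_1^{-1}v_0]=[3,-5,h-12]$, we find that
\[\big[C_3^{15t/z}P\big]=[3-60t,\ -5,\ z]=\big[C_2^{-4t}C_1^{-1}v_0\big].\]
The coefficients of $v_1$ in these two vectors are $3m$ and $-3$. Hence Lemma \ref{collision} applies unless $m=-1$. If $m=-1$, then $h=z+12$ is $7$ or $17$, and Lemma \ref{fourteen} applies.

\medskip\noindent{\it The case $b=3$.} Choose $m$ so that $z=h+9m$ satisfies $|z|\leq4$. Now
\[[P]=[3,\ 3+9m,\ z],\qquad [Q]=[3-9m,\ 3,\ z],\]
and $C_3^k$ subtracts $3kz$ from each of $y_1$ and $y_2$. We may assume that $|z|\geq3$. If $m=0$, Lemma \ref{fourteen} applies. By Corollary \ref{divides}, we are left with $z=\pm4$ and $m\not\equiv0\pmod4$.

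If $m\equiv1\pmod4$, then $12$ divides $3+9m$. If $m\equiv3\pmod4$, then $12$ divides $3-9m$. In both cases a power of $C_3$ produces a zero entry. If $m\equiv2\pmod4$, then $k=(2+3m)/z$ and $k'=(2-3m)/z$ are integers, and
\[[C_3^kP]=[-3-9m,\ -3,\ z],\qquad [C_3^{k'}Q]=[-3,\ 9m-3,\ z].\]
It follows that
\[[C_2^mC_3^kP]=[-3,\ -3,\ h]=[C_1^mC_3^{k'}Q].\]
The coefficients of $v_1$ in these two vectors are $3m$ and $-3m$, so Lemma \ref{collision} applies. This completes the proof of Theorem \ref{criterion}.

\section{Proof of Theorem \ref{mainth}}\label{mainproof}

\subsection{Preliminaries}\label{prelim}

We identify $\Q^n$ with the space of polynomials $x=\sum x_kX^k$ of degree less than $n$. Subscripts on polynomials denote coefficients. The companion matrix of a monic polynomial $p$ of degree $n$ is the map
\[A_px=Xx-x_{n-1}p.\]
Let $(f,g)$ be admissible, and put $C=A^{-1}B$ and $v=(f-g)/X$. Then $Cx=x+x_{n-1}v$. As $C$ is symplectic, the kernel of $C-1$ is $v^\perp$. We may therefore scale $\Omega$ so that $\Omega(x,v)=x_{n-1}$, that is, $C=C_v$.

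\begin{lemma}\label{pairings}
The vector $v$ is cyclic for $A$, and $\Omega(A^kv,v)=a_k$ for $k\geq1$.
\end{lemma}

\begin{proof}
The map $A$ is multiplication by $X$ on $\Q[X]/(f)$. Since $f$ and $g$ are coprime, $v$ is a unit of this ring, and so is cyclic (compare \cite[Lemma 4.1]{SV}). The rational functions $X^kv/f$ and $(A^kv)/f$ differ by a polynomial. Hence the coefficient of $X^{-1}$ in the expansion of $X^kv/f$ at infinity is $(A^kv)_{n-1}$. This gives
\[\frac{f-g}{f}=\sum_{k\geq1}\Omega(A^kv,v)X^{-k}.\]
The left side is invariant under $X\mapsto1/X$, so the lemma follows from (\ref{series}).
\end{proof}

\subsection{Proof of Theorem \ref{mainth} and of Theorem \ref{almostall}(1)}

Put $v_i=A^{-i}v$ for $0\leq i\leq3$. These vectors are roots of $\Gamma$. By Lemma \ref{pairings} they are linearly independent, as $n\geq4$, and $\Omega(v_i,v_j)=a_{j-i}$ for $i<j$. They thus form a chain of type $(a_1,a_2,a_3)$. Since $\Gamma$ is Zariski dense by \cite{BH}, both assertions follow from Theorem \ref{criterion}.

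\subsection{Proof of Theorem \ref{almostall}(2)}

We may assume that $c\neq0$. The pairs of monic reciprocal polynomials with $f_1-g_1=c$ depend on $n-1$ coefficients, and the number of them of height at most $H$ is of order $H^{n-1}$. Such a pair is admissible as soon as it is coprime. Some pair is coprime (see the beginning of subsection \ref{sharpproof}), so the resultant does not vanish identically. Hence only $O(H^{n-2})$ of the pairs are not admissible.

Write $\delta=f-g$. From (\ref{series}),
\[a_2=\delta_2-cf_1,\qquad a_3=\delta_3-\delta_2f_1+c(f_1^2-f_2).\]
Fix $\delta$, and fix all the coefficients of $f$ except $t=f_2=f_{n-2}$. There are $O(H^{n-2})$ ways of doing so. By (\ref{twist}), each admissible pair so obtained has a chain of type $(c,b,h_0-ct)$, where $1\leq b\leq c^2$, and $b$ and $h_0$ do not depend on $t$.

Let $\mathcal P$ be a finite set of primes congruent to $1$ modulo $|c|\cdot(c^2)!$. If the group is thin, then by Theorem \ref{criterion}(2) no prime of $\mathcal P$ divides $h_0-ct$. These primes do not divide $c$. The number of such $t$ with $|t|\leq H$ is therefore at most
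\[(2H+1)\prod_{q\in\mathcal P}\Big(1-\frac1q\Big)+O_{\mathcal P}(1).\]
By Dirichlet's theorem, the product can be made arbitrarily small. So the number of thin pairs is $o(H^{n-1})$.

\section{Proof of Theorem \ref{sharp}}\label{thinproof}

The group $\Sp_\Omega(\Z)$ contains $\Z^2$, generated by two transvections with independent orthogonal directions. Hence a hypergeometric group with a free subgroup of finite index is thin.

\subsection{A ping-pong lemma}

We keep the notation of subsection \ref{prelim}.

\begin{lemma}\label{pingpong}
Let $M_0,\dots,M_{n-2}$ be positive numbers, and put $M_{-1}=0$ and $M_{n-1}=1$. Suppose that for every $p=f-m(f-g)$ with $m\in\Z$, every $r=m(f-g)$ with $m\in\Z\setminus\{0\}$, and every $k$ with $0\leq k\leq n-2$, we have
\begin{align}
|p_1|-M_{n-2}&>1,& M_{k-1}+|p_k|&\leq M_k(|p_1|-M_{n-2}),\label{condP}\\
|r_1|-M_0&>1,& M_{n-1-k}+|r_k|&\leq M_k(|r_1|-M_0).\label{condR}
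\end{align}
Then $\Gamma$ is free on $A$ and $C$.
\end{lemma}

\begin{proof}
Let $\rho(x)=X^{n-1}x(1/X)$. For reciprocal $p$ we have $\rho A_p\rho(x)=(x-x_0p)/X=A_p^{-1}x$. Hence $E=\rho A=A^{-1}\rho$ is an involution, and
\[EAE=A^{-1},\qquad ECE=C^{-1},\qquad (Ex)_{n-1}=-x_{n-1}.\]
Let $K$ be the set of non-zero $x$ with $|x_k|\leq M_k|x_{n-1}|$ for all $k$. With $p$ and $r$ as in the statement and $x_{-1}=0$, we have
\[(AC^mx)_k=x_{k-1}-p_kx_{n-1},\qquad (\rho C^mx)_k=x_{n-1-k}+r_kx_{n-1}.\]
Since $p_{n-1}=p_1$ and $r_{n-1}=r_1$, the hypotheses show that $AC^m$ (for all $m$) and $\rho C^m$ (for $m\neq0$) map $K$ into itself and strictly increase $|x_{n-1}|$ on $K$.

Let $j$ and $m$ be non-zero. We write $A^jC^m=A^{j-1}(AC^m)$ if $j>0$, and $A^jC^m=EA^{-j-1}(\rho C^m)$ if $j<0$. In both cases $A^jC^m$ maps $K$ into $K\cup EK$ and strictly increases $|x_{n-1}|$. The same holds on $EK$, because $A^jC^mE=EA^{-j}C^{-m}$. Thus no non-empty product of such elements is trivial. As $A$ and $C$ have infinite order, the lemma follows.
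\end{proof}

\subsection{The examples}\label{sharpproof}

For an integer $\mu$ and $c\neq0$, put
\[f=X^n+\mu(X^{n-1}+X)+1,\qquad g=X^n+(\mu-c)(X^{n-1}+X)+1.\]
A common root would satisfy $X^{n-2}=X^n=-1$, hence $X=\pm1$, which is impossible for even $n$. So this is an admissible pair, and $f-g$ has leading coefficient $c$.

Exchanging $f$ and $g$ changes the sign of $c$, so it suffices to prove Theorem \ref{sharp} for $c\geq4$. Take $\mu=3$ if $c\geq6$, and take $\mu=2$ if $c\in\{4,5\}$ and $n\geq8$. Then $|p_1|\geq\mu$ and $|r_1|\geq2\mu$ in Lemma \ref{pingpong}, and $p_k=r_k=0$ for $2\leq k\leq n-2$. Set
\[\lambda=\mu-\tfrac23,\qquad M=\frac{\mu+\lambda^{-1}}{\lambda},\qquad \nu=2\mu-\lambda^{-1}.\]
The triple $(\lambda,M,\nu)$ is $(\frac43,\frac{33}{16},\frac{13}4)$ for $\mu=2$, and $(\frac73,\frac{72}{49},\frac{39}7)$ for $\mu=3$. In both cases
\[M\lambda^{3-n}\leq\tfrac23,\qquad 1<\lambda<\nu,\qquad \tfrac23+2\mu\leq M\nu,\qquad 1<M\leq\tfrac23\nu.\]
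Put $M_0=\lambda^{-1}$, and $M_k=\max(M\lambda^{1-k},\frac23)$ for $1\leq k\leq n-2$. Then $M_1=M$ and $M_{n-2}=\frac23$, so that $|p_1|-M_{n-2}\geq\lambda$ and $|r_1|-M_0\geq\nu$.

For $k=0$, the inequalities (\ref{condP}) and (\ref{condR}) follow at once. For $k=1$, they hold when $|p_1|=\mu$ and $|r_1|=2\mu$, and hence for larger values because $M>1$. For $k\geq2$, they follow from $M_{k-1}\leq\lambda M_k$ and $M_{n-1-k}\leq M\leq\frac23\nu$. Therefore $\Gamma$ is free, and so thin.

There remain $n\in\{4,6\}$ with $|c|\in\{4,5\}$, where thin examples are known. For $n=4$, take $f=(X-1)^4$ and $g=\Phi_8$ or $\Phi_5$ \cite{BT}. For $n=6$, take $f=(X-1)^4(X^2+1)$ and $g=\Phi_9$ or $\Phi_7$; these are the groups C-20 and C-19 of \cite[Table 2]{BDN2}. Theorem \ref{sharp} is proved.

\subsection{Proof of Theorem \ref{almostall}(3)}

Fix $0<\e<1$. For large $H$, all but a proportion $O(\e)$ of the admissible pairs of height at most $H$ satisfy
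\[|c|\geq\e H,\qquad \operatorname{dist}(f_1,c\Z)\geq\e|c|.\]
For these pairs, in the notation of Lemma \ref{pingpong}, we have $|p_1|\geq\e^2H$ and $|m|\leq(|p_1|+H)/(\e H)$. Hence
\[|p_k|\leq H(1+2|m|)\leq5\e^{-3}|p_1|.\]
Similarly, $|r_1|\geq\e H$ and $|r_k|\leq2\e^{-1}|r_1|$. Take $M_0=\dots=M_{n-2}=10\e^{-3}$. Then (\ref{condP}) and (\ref{condR}) hold as soon as $\e^2H\geq2M_0+2$, and the group is thin. Now let $\e\to0$.

\section{Proof of Theorem \ref{dwork}}\label{dworkproof}

\subsection{A Pascal array}

Put $N=n+1$. The substitution $X\mapsto-X$ conjugates $A_p$ to $-A_{p(-X)}$. After making it and exchanging the two polynomials, we may work with
\[f=\frac{X^N+1}{X+1},\qquad g=(X+1)^{N-1}.\]
Now $A^N=-1$. Put $u_j=A^jv$ and $T_j=C_{u_j}=A^jCA^{-j}$, so that $u_{j+N}=-u_j$. The group $\langle T_0,\dots,T_{N-1}\rangle$ is normal in $\Gamma$, with finite quotient generated by $A$. We must show that it is free on these generators.

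Since $(f-g)/f=1-(1+X)^N/(1+X^N)$, Lemma \ref{pairings} gives $\Omega(u_i,u_j)=\binom{N}{j-i}$ for $0<j-i<N$. Write a vector as $x=\sum_{i=0}^{N-1}\xi_iu_i$, extend the coefficients by $\xi_{i+N}=-\xi_i$, and define
\[Z(i,t)=\sum_{s=0}^t\binom ts\xi_{i-s}\qquad(i\in\Z,\ 1\leq t\leq N).\]
The only relation among $u_0,\dots,u_{N-1}$ is $\sum(-1)^iu_i=0$, and the sequence $\xi_i=(-1)^i$ gives $Z=0$. Thus the array $Z$ depends only on $x$. It satisfies
\begin{gather*}
Z(i,t+1)=Z(i,t)+Z(i-1,t),\\
Z(i+N,t)=-Z(i,t),\qquad Z(j,N)=\Omega(x,u_j).
\end{gather*}
The array of $u_k$ has the value $\binom ti$ at $(k+i,t)$, for $0\leq i<N$ and $1\leq t<N$. Put
\[L=\sum_{t=1}^{N-1}Z(0,t),\qquad R=\sum_{t=1}^{N-1}Z(t,t).\]
The recursion gives
\begin{equation}\label{edges}
Z(1,N)=Z(1,1)+L,\qquad Z(N-1,N)=Z(0,1)+R.
\end{equation}
Let $Y_0$ be the set of vectors $x$ such that
\begin{enumerate}
\item[(a)] $Z(0,t)>0$ and $Z(t,t)>0$ for $1\leq t<N$;
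\item[(b)] $|Z(i,t)|\leq Z(1,2)$ for $1\leq t<i<N$;
\item[(c)] $|Z(i,1)|\leq\min(L,R)$ for $1<i<N$.
\end{enumerate}
Put $Y_k=A^kY_0$. This set is defined by the same conditions, with $Z(k+i,t)$ in place of $Z(i,t)$. It contains $u_k$, and $Y_{k+N}=-Y_k$.

\begin{lemma}\label{pascal}
Let $x\in Y_0$, $0<k<N$ and $m\neq0$. Then $x'=\operatorname{sgn}(m)T_k^mx$ lies in $Y_k$, and its array $Z'$ satisfies $Z'(k+1,2)>Z(1,2)$.
\end{lemma}

\begin{proof}
Put $y=Z(k,N)$ and $\e=\operatorname{sgn}(m)$. Then $x'=\e x+|m|yu_k$, so that
\begin{equation}\label{newarray}
Z'(k+i,t)=\e Z(k+i,t)+|m|y\binom ti\qquad(0\leq i<N,\ 1\leq t<N).
\end{equation}

{\it Step 1.} By (a) and the recursion, $Z$ is positive on the triangle $\Delta=\{(i,t):0\leq i\leq t,\ 1\leq t<N\}$. Moreover, for $(i,t)\in\Delta$ and $t<t'\leq N$,
\begin{equation}\label{monotone}
Z(i,t)<Z(i',t')\quad\text{if }0<i'<t'\text{ and }0\leq i'-i\leq t'-t.
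\end{equation}
Indeed, $Z(i',t')$ is the sum of the positive values at $(i',t'-1)$ and $(i'-1,t'-1)$. If $t'=t+1$, one of these two points is $(i,t)$. Otherwise, one of them again satisfies the conditions in (\ref{monotone}), and we use induction. In particular $y>Z(1,2)>0$.

{\it Step 2.} We claim that
\begin{equation}\label{maximum}
|Z(i,t)|<y\qquad\text{for }1\leq t<N,\quad k+t-N\leq i\leq k.
\end{equation}
If $(i,t)\in\Delta$, this follows from (\ref{monotone}) with $(i',t')=(k,N)$. If not, then $t<i<N$ or $t<i+N<N$, and (b) gives $|Z(i,t)|\leq Z(1,2)<y$.

In particular, $|Z(k,t)|<y$ and $|Z(k+t,t)|=|Z(k+t-N,t)|<y$. By (\ref{newarray}), this proves (a) for $x'$.

{\it Step 3.} We claim that $|Z(k+1,2)|\leq y$. For $1<k<N-1$, this follows from (b). For $k=1$ and $k=N-1$ respectively, (c) and (\ref{edges}) give
\begin{align*}
0<Z(2,2)&=Z(1,1)+Z(2,1)\leq Z(1,1)+L=y,\\
|Z(N,2)|=Z(0,2)&=Z(0,1)-Z(N-1,1)\leq Z(0,1)+R=y.
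\end{align*}
By (\ref{newarray}), it follows that $Z'(k+1,2)\geq2y-y=y>Z(1,2)$. For $1\leq t<i<N$, we have $|Z'(k+i,t)|=|Z(k+i-N,t)|<y$ by (\ref{maximum}). This proves (b) for $x'$.

{\it Step 4.} Let $L'=\sum_tZ'(k,t)$ and $R'=\sum_tZ'(k+t,t)$, where $1\leq t<N$. All the terms of these sums are positive. To prove (c) for $x'$, we must show that $L'$ and $R'$ are at least $|Z(i,1)|$ whenever $i\not\equiv k,k+1\pmod N$. Note that $|Z(i,1)|\leq Z(1,2)$ for every $i$, by (b) and because $Z(1,2)=Z(0,1)+Z(1,1)$.

If $k>1$, the last term of $L'$ suffices, since by (\ref{monotone})
\[L'\geq y-Z(k,N-1)=Z(k-1,N-1)>Z(1,2).\]
If $k=1$, the first term gives $L'\geq y-Z(1,1)=L$. This suffices, by (c) and because $L\geq Z(0,1)$.

Similarly, if $k<N-1$, the last term of $R'$ gives
\[R'\geq y-Z(k-1,N-1)=Z(k,N-1)>Z(1,2).\]
If $k=N-1$, the first term gives $R'\geq y-Z(0,1)=R$. This suffices, by (c) and because $R\geq Z(1,1)$.
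\end{proof}

\subsection{End of the proof}

The set $\pm Y_j=Y_j\cup-Y_j$ and the function $q_j(x)=|Z(j+1,2)|$ depend only on $j$ modulo $N$. Let $j\not\equiv k\pmod N$ and $m\neq0$. Translating Lemma \ref{pascal} by $A^j$, we see that $T_k^m$ maps $\pm Y_j$ into $\pm Y_k$, and that $q_k(T_k^mx)>q_j(x)$ for $x\in\pm Y_j$.

A non-trivial reduced word in $T_0,\dots,T_{N-1}$ is conjugate either to a non-zero power of some $T_j$, which is not the identity, or to a word
\[w=T_{j_s}^{m_s}\cdots T_{j_1}^{m_1}\]
with non-zero exponents, distinct consecutive indices, and $j_s\neq j_1$. In the second case $q_{j_s}(wu_{j_s})>q_{j_s}(u_{j_s})$, so $w\neq1$. Hence the $T_j$ generate a free group of rank $N$, and Theorem \ref{dwork} follows.

\section{Remarks}\label{remarks}

\begin{remark}
Theorem \ref{criterion} also applies to the vectors $v_i=\gamma^{-i}v$, for any $\gamma\in\Gamma(f,g)$. Thus the group is arithmetic if $v,\gamma v,\gamma^2v,\gamma^3v$ are linearly independent and $|(\gamma v)_{n-1}|\leq3$. This adds the values $\pm3$ to the tests in \cite[Remark 5.1]{SV} and \cite[Proposition 1]{BDSS}.
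\end{remark}

\begin{remark}
Theorems \ref{mainth} and \ref{sharp} determine, in each degree, exactly which values of $c$ force arithmeticity. They do not classify the pairs with $|c|\geq4$. In particular, we do not know whether, for fixed $n$ and $c$, the thin groups fall into finitely many conjugacy classes; Theorem \ref{almostall}(2) only shows that they have density zero. Also, the thin examples of subsection \ref{sharpproof} are not cyclotomic when $n\geq8$. We have not decided whether there is a thin cyclotomic pair with $|c|=4$ in every even degree.
\end{remark}

\end{document}
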